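\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Harm}{\mathscr{H}}
\newcommand{\Ex}{\mathscr{E}}
\newcommand{\Cl}{\mathscr{Z}}
\newcommand{\Bd}{\mathscr{B}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\Fi}{\mathscr{F}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Intersection forms of complete hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the $L^2$ harmonic forms of every complete non-compact irreducible hyperk\"ahler $8$-manifold are self-dual $4$-forms, so that its intersection form is semi-definite. Nothing is assumed at infinity. In dimension $4n$ we prove the corresponding statement when the volume growth exponent exceeds $4n-8$, and with no condition on the volume we prove semi-definiteness on the classes of compact complex subvarieties. In these cases the linear growth hypothesis disappears from a theorem of Hitchin and from the topological obstruction proposed by Hausel and Swartz.
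\end{abstract}

\section{Introduction}

Let $M^{4n}$ be a connected complete hyperk\"ahler manifold, with its complex orientation. Its intersection form is the pairing $\int\gamma\wedge\gamma'$ on $H^{2n}_{cpt}(M,\R)$. Hitchin \cite[Theorem 4]{hitchin}, building on Gromov \cite{gromov} and Jost and Zuo \cite{jost-zuo}, showed that if one of the K\"ahler forms has a primitive of linear growth, then every $L^2$ harmonic form $\alpha$ has degree $2n$ and satisfies $*\alpha=(-1)^n\alpha$. Hausel and Swartz \cite{hausel-swartz} put forward the corresponding sign of the intersection form as a topological obstruction to such metrics, and gave a combinatorial proof of definiteness for toric hyperk\"ahler varieties. For quiver varieties definiteness is due to Nakajima \cite{nakajima}.

One would like an obstruction to complete hyperk\"ahler metrics as such. For $n=1$ the Bochner method provides it, since it excludes $L^2$ harmonic forms of type $(p,0)$ on a non-compact $M$ \cite{dodziuk}. For $n\geq2$ the Weitzenb\"ock formula on the remaining forms involves the full curvature tensor, and the results known to us need either Hitchin's primitive or a model for the metric at infinity. Fibered boundary metrics are treated in \cite{hhm}, and quasi-fibered boundary metrics, including those of generic quiver and toric varieties, in \cite{kottke-rochon,dimakis-rochon,rochon}. But in general no K\"ahler form is exact, and $M$ may even have infinite topological type \cite{akl,goto}.

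Here we use neither a primitive nor a model. Compact factors have to be excluded, because the product of a K3 surface with the Eguchi--Hanson space has an indefinite form. We say that $M$ {\em has no compact factor} in either of the following cases:
\begin{itemize}
\item $M$ is non-compact and $TM$ has no parallel quaternionic subbundle other than $0$ and $TM$ (for instance, the holonomy is $Sp(n)$);
\item $M$ is simply connected and none of its de Rham factors is compact.
\end{itemize}
Fix $o\in M$, let $V(r)$ be the volume of the ball of radius $r$ about $o$, and put
$$\nu(M)=\limsup_{r\to\infty}\frac{\log V(r)}{\log r}.$$
By a theorem of Calabi and Yau \cite{yau76}, $\nu(M)\geq1$ whenever $M$ is non-compact. We have two main results.

\begin{thm}\label{main}
Suppose that $M^{4n}$ has no compact factor, and that $n\leq2$ or, more generally, $\nu(M)>4n-8$. Then every $L^2$ harmonic form on $M$ is primitive and of type $(n,n)$ for all the complex structures. Consequently $H^k_{cpt}(M,\R)\to H^k(M,\R)$ is zero for $k\neq2n$, and $(-1)^n$ times the intersection form is positive definite on its image for $k=2n$.
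\end{thm}

We do not know whether the condition on $\nu$ can be dropped for $n\geq3$. It can for the classes which come from complex geometry. Let $\A^k\subset H^k_{cpt}(M,\C)$ be spanned by the closed compactly supported currents which have pure Hodge type for one of the complex structures; the complex structure may vary with the current. This space contains the classes of all compact complex subvarieties. For the varieties of \cite{hausel-swartz}, $\A^{2n}$ is the whole of $H^{2n}_{cpt}$.

\begin{thm}\label{index}
Suppose that $M^{4n}$ has no compact factor, with $n$ and $\nu(M)$ arbitrary. If $k\neq2n$, then $\A^k$ maps to zero in $H^k(M,\C)$. If $c\in\A^{2n}$ is real, then $(-1)^n\,c\cdot c\geq0$, with equality only if $c$ maps to zero in $H^{2n}(M,\R)$. In particular, every compact complex Lagrangian submanifold of $M$ has non-negative Euler characteristic.
\end{thm}

Both proofs rest on a substitute for an exact K\"ahler form, which exists on every $M$. Let $\Herm$ be the bundle of symmetric endomorphisms of $TM$ which commute with the quaternions, with the metric $\langle S,T\rangle=\tr ST$. Section~2 is devoted to the following statement.

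\begin{thm}\label{polarization}
Every complete hyperk\"ahler manifold $M$ carries a smooth section $e$ of $\Herm$ with these properties.
\begin{itemize}
\item[(a)] $0\leq e\leq1$, $\nabla^*\nabla e=0$, and $\tr e=4m$ for an integer $m\geq\nu(M)/4$.
\item[(b)] $\int_M\langle S,e\rangle=0$ for every smooth integrable section $S$ of $\Herm$ with $\dv S=0$.
\item[(c)] If $M$ has no compact factor, then $e$ is positive definite at every point.
\end{itemize}
\end{thm}

Property (b) plays the role of exactness. Unlike a K\"ahler form, $e$ need not be parallel, and it degenerates at infinity in $n-m$ quaternionic directions. Section~3 deals with both difficulties by means of mixed Hodge--Riemann relations, and proves a vanishing theorem for all hyperholomorphic bundles (Theorem~\ref{bundles}).

Several of the tools are borrowed. The differentials $d_1,d_2$ and their K\"ahler identities are Verbitsky's \cite{verbitsky}, and the correspondence between $\Herm$ and $(0,2)$-forms is as in \cite{alesker-verbitsky}. The linear Hodge--Riemann relations are due to Timorin \cite{timorin} and, for degenerate forms, to Xiao \cite{xiao}. Their passage to global statements follows the method of Dinh and Nguy\^en \cite{dinh-nguyen} for compact K\"ahler manifolds. The use of the heat flow to produce a non-negative form with parallel kernel is modelled on the work of Ni and Tam \cite{ni-tam} on non-negative bisectional curvature.

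\section{Constructing the polarization}

Our aim in this section is Theorem~\ref{polarization}. If $M$ is compact we can take $e=0$, so we assume that it is not. We identify vectors with covectors, and write $\Delta=-\nabla^*\nabla$ on all tensor bundles.

We first recall the operators of \cite{verbitsky}. Let $B$ be a {\em hyperholomorphic} bundle, that is, a Hermitian bundle with a unitary connection whose curvature $2$-form is invariant under the unit quaternions. All the bundles $\Lambda^{p,q}$, taken with respect to the complex structure $I$, are examples. Put $\Lambda^q(B)=\Lambda^{0,q}\otimes B$. The map $j\theta=J\bar\theta$ of $\Lambda^{0,1}$ is antilinear, and $j^2=-1$. For a real covector $\xi$ let $\rho_1\xi=\xi^{0,1}$ and $\rho_2\xi=(J\xi)^{0,1}$, so that $j\rho_1=\rho_2$ and $j\rho_2=-\rho_1$. In an orthonormal frame $\xi_i$ define
$$d_a=\sum_i\rho_a\xi_i\wedge\nabla_i\quad(a=1,2),\qquad
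\Omega_h=\frac12\sum_{i,k}h_{ik}\,\rho_1\xi_i\wedge\rho_2\xi_k\quad(h\in\Herm).$$
Thus $d_1=\bar\partial$. If $\lambda_1\geq\dots\geq\lambda_n$ are the eigenvalues of $h$ on $n$ orthogonal quaternionic lines, then $\Omega_h=\sum\lambda_l\,\theta_l\wedge j\theta_l$ in a unitary basis $\theta_l,j\theta_l$ of $\Lambda^{0,1}$. We write $\Omega$ for the form of $h=1$, and $L$ for multiplication by $\Omega$. With $\Box=d_1d_1^*+d_1^*d_1$ one has
\begin{equation}\label{identities}
d_ad_b+d_bd_a=0,\qquad d_ad_b^*+d_b^*d_a=\delta_{ab}\Box,\qquad [L,\Box]=0.
\end{equation}
Indeed, for a unit vector $\zeta\in\C^2$ we have $\zeta_1\rho_1+\zeta_2\rho_2=\rho_1\circ v$ with $v$ a unit quaternion. As the curvature is invariant under $v$, the operator $\zeta_1d_1+\zeta_2d_2$ has square zero and its Weitzenb\"ock formula is independent of $\zeta$. This gives the first two identities. The third follows from $[L,d_1^*]=d_2$.

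When $B$ is trivial, Ricci-flatness gives $2\Box=-\Delta$, so $d_1$ and $d_2$ commute with $\Delta$. For a vector field $X$ let $DX$ be the orthogonal projection of $\nabla X$ to $\Herm$. Since $\rho_1\xi\wedge\rho_2\xi$ does not change when $\xi$ is multiplied by a unit quaternion,
\begin{equation}\label{D}
4\,\Omega_{DX}=d_1\rho_2X-d_2\rho_1X.
\end{equation}
Hence $D$, its formal adjoint $-\dv$, and the operators $h\mapsto d_a\Omega_h$ all commute with $\Delta$.

Next we list what we need about the heat equation. Let $u_t$ be the heat kernel of $\Delta$ with pole at $o$, and $r$ the distance from $o$. Since $M$ is complete and Ricci-flat, the following hold with constants $C=C(n)$.
\begin{itemize}
\item Volumes of balls are doubling, bounded harmonic functions are constant \cite{yau75}, and $\int u_t=1$.
\item The function $t^{2n}u_t$ is non-decreasing in $t$, and
\begin{equation}\label{kernel}
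u_t\leq\frac{C}{V(\sqrt t)}\exp\Big(-\frac{r^2}{5t}\Big),\qquad t\,|\nabla\log u_t|^2\leq C\Big(1+\frac{r^2}{t}\Big);
\end{equation}
see \cite{li-yau}, and \cite{kotschwar} for the last inequality. In particular $t^2\int u_t|\nabla\log u_t|^4\leq C$.
\item The value at $(x,t)$ of a non-negative subsolution of the heat equation is at most $C$ times its mean over $\{y:d(x,y)<R\}\times[t-R^2,t]$ \cite{li-tam}.
\item There are cutoff functions $\chi_R$, equal to $1$ for $r\leq R$ and to $0$ for $r\geq2R$, with $R|\nabla\chi_R|+R^2|\Delta\chi_R|\leq C$ \cite[Theorem 6.33]{cheeger-colding}.
\end{itemize}
Let $x_t$ be the Brownian motion with generator $\Delta$ started at $x$ (see \cite{hsu}). For a tensor field $W$, let $W[t]$ be $W(x_t)$ parallel transported back to $x$ along the path. For bounded $W$ the heat semigroup is $P_tW(x)=\EE_xW[t]$, and by It\^o's formula every bounded solution of $\partial_tY=\Delta Y$ satisfies $Y_{t+\tau}=P_tY_\tau$. An expectation $\EE$ without subscript refers to $x=o$.

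\begin{prop}\label{smoothing}
Let $G$ be one of the operators $D$, $\dv$, $h\mapsto d_a\Omega_h$, and let $W$ be a bounded section of the bundle on which it acts. Then
$$t\,\|\partial_tP_tW\|_\infty+\sqrt t\,\|GP_tW\|_\infty\leq C\|W\|_\infty.$$
\end{prop}

{\em Proof:} Let $\|W\|_\infty=1$ and $Y_\tau=P_\tau W$. By the local energy inequalities for the heat equation and volume doubling, the means of $|\nabla Y|^2$ and $|\partial_\tau Y|^2$ over $\{y:d(x,y)<\sqrt t/2\}\times[3t/4,t]$ are at most $C/t$ and $C/t^2$. Both $GY$ and $\partial_\tau Y$ solve the heat equation, so their squared norms are subsolutions. Since $|GY|\leq C|\nabla Y|$, the mean value inequality finishes the proof. \hfill$\square$

\medskip
Let $\Bd$ be the space of bounded sections $T$ of $\Herm$ with $\Delta T=0$. Such a $T$ has constant trace and is fixed by $P_t$. Letting $t\to\infty$ in Proposition~\ref{smoothing} gives
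\begin{equation}\label{closed}
\dv T=0,\qquad d_1\Omega_T=d_2\Omega_T=0.
\end{equation}
Moreover $T[t]$ is a bounded martingale, so it converges, almost surely and in $L^2$, to a limit $T[\infty]$.

By Caccioppoli's inequality the integral of $|\nabla T|^2$ over $\{r\leq R\}$ grows at most polynomially. Together with (\ref{kernel}) this justifies the integrations by parts against $u_t$ below: one inserts $\chi_R$, and the terms containing its derivatives tend to zero.

\begin{prop}\label{bounded}
The space $\Bd$ is finite dimensional, and $(T,T')=\EE\langle T[\infty],T'[\infty]\rangle$ is an inner product on it. For $T\in\Bd$ we have $t\int u_t|\nabla T|^2\to0$ as $t\to\infty$.
\end{prop}

{\em Proof:} The functions $P_t|T|^2$ increase to a bounded function fixed by the semigroup, which is therefore constant. So $(T,T)=\sup|T|^2$. We count dimensions as in \cite{li}. Evaluation at a point is a contraction, so orthonormal $T_1,\dots,T_N$ satisfy $\sum|T_i|^2\leq\operatorname{rank}\Herm$ everywhere. Applying $P_t$ and letting $t\to\infty$ gives $N\leq\operatorname{rank}\Herm$.

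By It\^o's formula, $2\int_t^\infty\!\int u_\tau|\nabla T|^2\,d\tau=\EE\,|T[\infty]-T[t]|^2$, which tends to $0$. The last assertion follows because $u_t\leq2^{2n}u_\tau$ for $t\leq\tau\leq2t$. \hfill$\square$

\medskip
Let $S$ be as in Theorem~\ref{polarization}(b). There is a unique $T_S\in\Bd$ such that
$$(T_S,H)=\int\langle S,H\rangle\quad\mbox{for all }H\in\Bd.$$
The main point is that $T_S$ annihilates the directions in which heat spreads.

\begin{prop}\label{key}
$\sqrt t\int|T_S\nabla u_t|\to0$ as $t\to\infty$.
\end{prop}

{\em Proof:} Write $T=T_S$. We first claim that
\begin{equation}\label{compare}
\int\langle S,P_tW\rangle-\int u_t\langle T,W\rangle\longrightarrow0\qquad(t\to\infty),
\end{equation}
uniformly over smooth sections $W$ of $\Herm$ with $|W|\leq1$. Take $t_i\to\infty$ and such sections $W_i$. By Proposition~\ref{smoothing} and interior regularity we can pass to a subsequence for which $P_{t_i-\tau}W_i$ converges locally uniformly, for every fixed $\tau$, to one and the same $H\in\Bd$. The first integral in (\ref{compare}) then tends to $(T,H)$. The second is $\EE\langle T[t_i],W_i[t_i]\rangle$. If $T[t_i]$ is replaced by $T[\tau]$ it changes by at most $(\EE|T[\infty]-T[\tau]|^2)^{1/2}$, and by the Markov property it becomes
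$$\EE\big\langle T[\tau],(P_{t_i-\tau}W_i)[\tau]\big\rangle\longrightarrow\EE\langle T[\tau],H[\tau]\rangle.$$
Letting $\tau\to\infty$ we see that it also tends to $(T,H)$. This proves the claim.

Now let $X$ be a smooth compactly supported vector field with $|X|\leq1$. All the estimates which follow are uniform in $X$. The sections $Y_\sigma=DP_\sigma X$ solve the heat equation, and $|Y_\sigma|\leq C/\sqrt\sigma$. For $t\leq\tau<2t$ put
$$a(\tau)=\int u_\tau\langle T,Y_{2t-\tau}\rangle=-\int\langle T\nabla u_\tau,P_{2t-\tau}X\rangle,$$
where we used $\dv T=0$. We have $\int\langle S,D(\chi_RP_{2t}X)\rangle=0$, and $S$ is integrable, so
$$\int\langle S,P_tY_t\rangle=\int\langle S,Y_{2t}\rangle=0.$$
Hence $a(t)=o(t^{-1/2})$ by (\ref{compare}). Since $\Delta T=0$,
$$a'(\tau)=\int\big\langle(\Delta u_\tau)T-\Delta(u_\tau T),Y_{2t-\tau}\big\rangle=-2\int\big\langle\nabla_{\nabla u_\tau}T,Y_{2t-\tau}\big\rangle.$$
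By (\ref{kernel}) and Proposition~\ref{bounded},
$$|a'(\tau)|\leq\frac{C}{\sqrt{2t-\tau}}\Big(\int u_\tau|\nabla T|^2\Big)^{1/2}\Big(\int\frac{|\nabla u_\tau|^2}{u_\tau}\Big)^{1/2}=\frac{o(1/t)}{\sqrt{2t-\tau}}.$$
Integrating from $t$ to $2t$ we get $\int\langle T\nabla u_{2t},X\rangle=o(t^{-1/2})$. It remains to take the supremum over $X$. \hfill$\square$

\medskip
To count those directions we use the weighted Fisher information
$$\Fi_T(t)=\int\frac{\langle T\nabla u_t,\nabla u_t\rangle}{u_t}.$$
For $T=1$ the next computation is the familiar one behind the entropy formula \cite{ni}.

\begin{prop}\label{fisher}
If $T\in\Bd$ and $T\geq0$, then $2t\Fi_T(t)\leq\tr T$. Moreover
$$\nu(M)\leq\limsup_{t\to\infty}\,2t\Fi_1(t).$$
\end{prop}

{\em Proof:} We may assume $\tr T>0$. Let $A$ be the Hessian of $\log u_t$. Both $u_t$ and $\nabla u_t$ solve the heat equation, so
$$(\partial_t-\Delta)\frac{\nabla u_t\otimes\nabla u_t}{u_t}=-2u_tA^2.$$
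Pair this with $\chi_RT$, integrate over $M\times[t_1,t_2]$, and let $R\to\infty$. Since $\langle T,A^2\rangle\geq0$, we find that $\Fi_T$ is locally absolutely continuous and $\Fi_T'=-2\int u_t\langle T,A^2\rangle$. Now $\langle T,A\rangle^2\leq\tr T\,\langle T,A^2\rangle$, and $\dv T=0$ gives $\Fi_T=-\int u_t\langle T,A\rangle$ for almost all $t$. Thus $\Fi_T'\leq-2\Fi_T^2/\tr T$, which integrates to the first assertion.

The entropy $-\int u_t\log u_t$ has derivative $\Fi_1(t)$, and by (\ref{kernel}) it is at least $\log V(\sqrt t)-C$. So if $2t\Fi_1(t)\leq c$ for all large $t$, then $\log V(\sqrt t)\leq c\log\sqrt t+O(1)$. \hfill$\square$

\medskip
We can now define $e$. Let $T_1,\dots,T_N$ span the space of all the $T_S$. For a Brownian path started at $x$, let $\Pi$ be the orthogonal projection of $T_xM$ onto $\bigcap_i\ker T_i[\infty]$, and set
$$e(x)=\EE_x\Pi=\lim_{l\to\infty}\lim_{t\to\infty}P_t\Big(\big(1+l\textstyle\sum_iT_i^2\big)^{-1}\Big)(x).$$
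Clearly $0\leq e\leq1$. By the Markov property $e[t]$ is the conditional expectation of $\Pi$ given the path up to time $t$. Hence $P_te=e$, so that $e\in\Bd$, and $e[\infty]=\Pi$. The constant $\tr e$ equals $\tr\Pi$ and is therefore of the form $4m$. Property (b) holds because
$$\int\langle S,e\rangle=(T_S,e)=\EE\langle T_S[\infty],\Pi\rangle=0.$$

The random vectors $Z_t=\sqrt t\,(\nabla\log u_t)[t]$ are bounded in $L^4$. Proposition~\ref{key} says that $T_i[t]Z_t\to0$ in $L^1$, and so the same is true of $T_i[\infty]Z_t$. There is an almost surely finite random constant $\kappa$, independent of $t$, with $|(1-\Pi)Z_t|\leq\kappa\sum_i|T_i[\infty]Z_t|$. Thus $(1-\Pi)Z_t\to0$ in probability, and by the $L^4$ bound also in $L^2$. As $e[t]\to\Pi$ in $L^2$,
\begin{equation}\label{complement}
t\Fi_{1-e}(t)=\EE\big\langle(1-e[t])Z_t,Z_t\big\rangle\longrightarrow0.
\end{equation}
Proposition~\ref{fisher} now gives $\nu(M)\leq\limsup2t\Fi_e(t)\leq4m$, which completes (a).

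For (c) we argue as in Hamilton's strong maximum principle \cite{hamilton}. The sum $\sigma$ of the $l$ smallest eigenvalues of $e$ is non-negative and is a concave function of $e$, so $\sigma\geq P_t\sigma$. If $\sigma$ vanishes at one point, it therefore vanishes identically. So $\ker e$ is a subbundle. For a local section $X$ of it we have $(\nabla_ie)X=-e\nabla_iX$, and then
$$0=\Delta\langle eX,X\rangle=-2\sum_i\langle e\nabla_iX,\nabla_iX\rangle.$$
Hence $\ker e$ is a parallel quaternionic subbundle. It is not $TM$, because $4m\geq\nu(M)\geq1$. This settles the first case in the definition of having no compact factor. In the second case $M=M'\times M''$ with $TM'=\ker e$. The heat kernel of $M$ is the product of those of the factors, and the projection onto $TM'$ is at most $1-e$. By (\ref{complement}) the Fisher information of the heat kernel of $M'$ is $o(1/t)$. If $M'$ were non-compact, Proposition~\ref{fisher} for $M'$ would contradict $\nu(M')\geq1$. So $M'$ is compact, hence a point, and Theorem~\ref{polarization} is proved.

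\section{Mixed Hodge--Riemann pairing}

We now use $\Omega_e$ as a polarization on forms with values in a hyperholomorphic bundle $B$. The linear algebra which we need is the following.

\begin{thm}{\rm\cite[Theorem 3.1]{xiao}}\label{xiao}
Consider forms with constant coefficients on $\C^n$. Let $\omega$ be a positive $(1,1)$-form, let $q=a+b\leq\mu\leq n$, and let $\omega_1,\dots,\omega_{\mu-q+1}$ be semi-positive $(1,1)$-forms of rank at least $\mu$. Put $\Psi=\omega^{n-\mu}\wedge\omega_1\wedge\dots\wedge\omega_{\mu-q}$. Then
$$i^{a-b}(-1)^{q(q-1)/2}\,\alpha\wedge\bar\alpha\wedge\Psi>0$$
for every non-zero $(a,b)$-form $\alpha$ with $\alpha\wedge\Psi\wedge\omega_{\mu-q+1}=0$.
\end{thm}

Extend $j$ multiplicatively to $\Lambda^{0,*}$, and define a sesquilinear pairing of $\Lambda^*(B)$ with values in $\Lambda^{0,*}$ by $\{\theta\otimes b,\theta'\otimes b'\}=\langle b,b'\rangle\,\theta\wedge j\theta'$. We identify sections of $\Lambda^{0,2n}$ with functions by dividing by $\Omega^n/n!$; those in the image of $d_1$ or $d_2$ are then divergences. Since $jd_1=d_2j$ and $jd_2=-d_1j$ on scalar forms, for $\alpha$ of degree $q$ we have
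\begin{equation}\label{leibniz}
\begin{array}{l}
d_1\{\alpha,\beta\}=\{d_1\alpha,\beta\}-(-1)^q\{\alpha,d_2\beta\},\\[1mm]
d_2\{\alpha,\beta\}=\{d_2\alpha,\beta\}+(-1)^q\{\alpha,d_1\beta\}.
\end{array}
\end{equation}
For $q<n$, $h\in\Herm$ and $\alpha\in\Lambda^q(B)$ put
$$\Phi_h\alpha=\Omega^{n-q}\wedge\Omega_h\wedge\alpha,\qquad
Q_h(\alpha)=(-1)^{q(q-1)/2}\{\alpha,\alpha\}\wedge\Omega^{n-q-1}\wedge\Omega_h.$$

\begin{prop}\label{linear}
Let $h\geq0$ at a point of $M$. If $h$ has quaternionic rank at least $q$, then $Q_1$ is positive definite on $\ker\Phi_h\subset\Lambda^q(B)$. If the rank is at least $q+1$, then so is $Q_h$.
\end{prop}

{\em Proof:} A unitary basis of $B$ reduces us to $B=\C$. Diagonalize $h$, and identify $\theta_l$ with $dz_l$ and $j\theta_l$ with $d\bar z_l$ on $\C^n$. Then $\omega=i\Omega$ is positive, and $\omega_h=i\Omega_h$ is semi-positive, with rank equal to the quaternionic rank of $h$. The kernel of $\Phi_h$ splits by bidegree, and different bidegrees are orthogonal for $Q_1$ and $Q_h$. On $(a,b)$-forms $j\alpha=(-1)^b\bar\alpha$, so that
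$$Q_h(\alpha)\,\frac{\omega^n}{n!}=i^{a-b}(-1)^{q(q-1)/2}\,\alpha\wedge\bar\alpha\wedge\omega^{n-q-1}\wedge\omega_h.$$
Apply Theorem~\ref{xiao}, first with $\mu=q$ and $\omega_1=\omega_h$, and then with $\mu=q+1$, $\omega_1=\omega_h$ and $\omega_2=\omega$. \hfill$\square$

\medskip
Inside the $L^2$ sections of $\Lambda^q(B)$, let $\Harm^q=\Harm^q(B)$ be the kernel of $\Box$, let $\Cl^q$ consist of the forms killed by both $d_1$ and $d_2$ as distributions, and let $\Ex^q$ be the closure of $d_1d_2C_c^\infty$. If $\Psi$ is a smooth bounded scalar form with $d_1\Psi=d_2\Psi=0$, then multiplication by $\Psi$ preserves $\Cl^*$ and $\Ex^*$, and (\ref{leibniz}) gives
\begin{equation}\label{stokes}
\int\{\gamma,\beta\}\wedge\Psi=\int\{\beta,\gamma\}\wedge\Psi=0\qquad(\gamma\in\Ex^*,\ \beta\in\Cl^*).
\end{equation}
The equation $\{\alpha,\star\beta\}=\langle\alpha,\beta\rangle$ defines a parallel unitary map $\star:\Lambda^q(B)\to\Lambda^{2n-q}(B)$. By (\ref{leibniz}) and $j\Omega=\Omega$,
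\begin{equation}\label{star}
\star d_1^*=\pm d_2\star,\qquad\star d_2^*=\pm d_1\star,\qquad\star L^*=L\star.
\end{equation}
In particular $\star$ preserves $\Harm^*$, as do $L$ and $L^*$.

Since $M$ is complete, $d_a+d_a^*$ and its powers are essentially self-adjoint \cite{chernoff}. So harmonic forms are killed by $d_a$ and $d_a^*$, and the spectral projections of $\Box$ commute with $d_a$, $d_a^*$, $L$ and $\star$. We write $E_N$ for the spectral projection belonging to the interval $[1/N,N]$.

\begin{prop}\label{dd}
There is an orthogonal decomposition $\Cl^q=\Harm^q\oplus\Ex^q$. Moreover $d_1d_2\beta\in\Ex^*$ for every $\beta$ in the domain of $\Box$.
\end{prop}

{\em Proof:} For $\beta\in C_c^\infty$, (\ref{identities}) gives $\|d_1d_2\beta\|\leq\|\Box\beta\|$, and $C_c^\infty$ is a core for $\Box$. This proves the second statement. The spaces $\Harm^q$ and $\Ex^q$ are orthogonal subspaces of $\Cl^q$. Let $\gamma\in\Cl^q$ be orthogonal to $\Harm^q$, so that $E_N\gamma\to\gamma$, and put $\beta=\Box^{-2}E_N\gamma\in\Cl^q$. Then
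$$E_N\gamma=d_1d_1^*d_2d_2^*\beta=-d_1d_2(d_1^*d_2^*\beta),$$
which lies in $\Ex^q$. \hfill$\square$

\begin{prop}\label{lefschetz}
Let $q<n$, and let $h\in\Bd$ satisfy $0\leq h\leq1$. If $q\geq1$, assume that the eigenvalue $\lambda_q(h)$ has a positive lower bound on $M$. Then $\Phi_h:\Ex^q\to\Ex^{2n-q+2}$ is an isomorphism.
\end{prop}

{\em Proof:} For $q\leq1$ both spaces are zero, so let $q\geq2$. The sections $h_s=s+(1-s)h$, $0\leq s\leq1$, satisfy (\ref{closed}). Their eigenvalues range over a compact set on which the rank is at least $q$. By Proposition~\ref{linear} and compactness there are positive constants $C_1,C_2$, independent of $s$ and of the point of $M$, such that
$$|\gamma|^2\leq C_1Q_1(\gamma)+C_2|\Phi_{h_s}\gamma|^2\qquad(\gamma\in\Lambda^q(B)).$$
For $\gamma\in\Ex^q$ we have $\int Q_1(\gamma)=0$ by (\ref{stokes}). So the operators $\Phi_{h_s}:\Ex^q\to\Ex^{2n-q+2}$ are uniformly bounded below. They depend continuously on $s$ in norm, so by the method of continuity it is enough to show that $\Phi_1=L^{n-q+1}$ has dense image.

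Let $\eta\in\Ex^{2n-q+2}$ be orthogonal to the image. By Proposition~\ref{dd}, $E_N$ preserves $\Ex^*$, so $\eta_N=E_N\eta$ has the same properties. Then $d_2^*d_1^*(L^*)^{n-q+1}\eta_N=0$, which by (\ref{star}) says that $\Phi_1(d_1d_2\star\eta_N)=0$. But $d_1d_2\star\eta_N$ lies in $\Ex^q$, where $\Phi_1$ is injective. So $d_2^*d_1^*\eta_N=0$. Thus $\eta_N$ is orthogonal to $\Ex^{2n-q+2}$ and must vanish, and $\eta=\lim\eta_N=0$. \hfill$\square$

\begin{thm}\label{bundles}
Let $B$ be a hyperholomorphic bundle on a complete hyperk\"ahler manifold $M^{4n}$, and let $m\geq\nu(M)/4$ be the integer of Theorem~\ref{polarization}.
\begin{itemize}
\item[(a)] $\Harm^q(B)=\Harm^{2n-q}(B)=0$ for $q<m$.
\item[(b)] If $M$ has no compact factor and $m<n$, the same holds for $q=m$.
\item[(c)] If $M$ has no compact factor and $l\neq n$, then every compactly supported $\bar\partial$-closed $B$-valued $(0,l)$-current is orthogonal to $\Harm^l(B)$.
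\end{itemize}
\end{thm}

{\em Proof:} Let $\alpha,\beta\in\Harm^*$ have degrees adding up to $2n-2$. The formula $\langle S,h\rangle=\{\alpha,\beta\}\wedge\Omega_h$ defines an integrable section $S$ of $\Herm\otimes\C$. By (\ref{D}) and (\ref{leibniz}), $\int\langle S,DX\rangle=0$ for all compactly supported $X$, so $\dv S=0$. Theorem~\ref{polarization}(b) gives
\begin{equation}\label{exact}
\int\{\alpha,\beta\}\wedge\Omega_e=0.
\end{equation}
Since $\star$ preserves $\Harm^*$, this says that $\Omega_e\wedge\alpha$ is orthogonal to $\Harm^*$. By (\ref{closed}) and Proposition~\ref{dd} we conclude that $\Omega_e\wedge\Harm^*\subset\Ex^*$.

Now let $q<n$ and let $\alpha\in\Harm^q$ be primitive, meaning that $L^{n-q+1}\alpha=0$. Put $e_s=s+(1-s)e$. Then
$$\Phi_{e_s}\alpha=(1-s)\,\Omega_e\wedge L^{n-q}\alpha\in\Ex^{2n-q+2}.$$
Proposition~\ref{lefschetz} applies to $e_s$ for $0<s\leq1$. If $q\leq m$ it also applies for $s=0$: the $\lambda_l(e)$ lie in $[0,1]$ and have sum $m$, so $\lambda_q(e)\geq1/n$ for $1\leq q\leq m$. In each of these cases we obtain a form $\alpha_s\in\alpha+\Ex^q$ with $\Phi_{e_s}\alpha_s=0$. By (\ref{stokes}) and (\ref{exact}),
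\begin{equation}\label{energy}
\int Q_{e_s}(\alpha_s)=\int Q_{e_s}(\alpha)=s\int Q_1(\alpha).
\end{equation}

Suppose that $q<m$, or that $q=m<n$ and $M$ has no compact factor. In both cases $e$ has rank at least $q+1$ at every point. Then (\ref{energy}) with $s=0$ and Proposition~\ref{linear} force $\alpha_0=0$, so $\alpha\in\Harm^q\cap\Ex^q=0$. The pointwise Lefschetz decomposition for $L$ preserves $\Harm^*$. Hence every element of $\Harm^l$ is a sum of forms $L^i\alpha$ with $\alpha$ harmonic and primitive of degree at most $\min(l,2n-l)$. This proves (a) and (b).

For (c), let $q<n$ be arbitrary. Over a compact subset of $M$ the $e_s$, $0\leq s\leq1$, are uniformly positive definite, so there $Q_{e_s}(\alpha_s)\geq c|\alpha_s|^2$ with $c>0$ independent of $s$. Elsewhere $Q_{e_s}(\alpha_s)\geq0$. By (\ref{energy}), $\alpha_s\to0$ in $L^2_{loc}$ as $s\to0$. If $\varphi$ is smooth and compactly supported with $d_1\varphi=0$, then by (\ref{leibniz}) it pairs to zero with $\Ex^*$, because $d_1d_2=-d_2d_1$. Therefore
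$$\int\{\varphi,L^i\alpha\}=\int\{\varphi,L^i\alpha_s\}\longrightarrow0.$$
If $\varphi$ has degree $l\neq n$, the forms $L^i\alpha$ with $q<n$ span $\Harm^{2n-l}=\star\Harm^l$, so $\varphi$ is orthogonal to $\Harm^l$. Finally, by Dolbeault's theorem with compact supports, a current as in (c) differs from such a $\varphi$ by $\bar\partial$ of a compactly supported current, and this is orthogonal to $\Harm^l$ as well. \hfill$\square$

\medskip
We return to ordinary forms. For $B=\Lambda^{p,0}$ the space $\Harm^q(B)$ is the space of $L^2$ harmonic $(p,q)$-forms. If $\gamma$ is closed and compactly supported, we write $\gamma^H$ for its orthogonal projection to the $L^2$ harmonic forms. By the Hodge--Kodaira decomposition, $\gamma-\gamma^H$ lies in the $L^2$ closure of $dC_c^\infty$. So for two such forms of complementary degrees
\begin{equation}\label{projection}
\int\gamma\wedge\gamma'=\int\gamma^H\wedge\gamma'^H.
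\end{equation}
By Poincar\'e duality, $\gamma^H=0$ then implies that $\gamma$ is exact. A primitive $(n,n)$-form $\alpha$ satisfies $*\alpha=(-1)^n\alpha$. If $\gamma$ is real and $*\gamma^H=(-1)^n\gamma^H$, then (\ref{projection}) becomes
\begin{equation}\label{sign}
(-1)^n\int\gamma\wedge\gamma=\|\gamma^H\|^2.
\end{equation}

{\em Proof of Theorem~\ref{main}:} As $\nu(M)\geq1$, the inequality $\nu(M)>4n-8$ is automatic for $n\leq2$. It gives $m\geq n-1$. By Theorem~\ref{bundles}(a) and (b) there are no $L^2$ harmonic $(p,q)$-forms with $q\neq n$, and by conjugation there are none with $p\neq n$. Multiplication by the K\"ahler form $\omega_I$ preserves $L^2$ harmonic forms, so those of type $(n,n)$ are primitive. Any of the complex structures can be taken as $I$. The topological statements follow from (\ref{projection}) and (\ref{sign}). \hfill$\square$

\medskip
{\em Proof of Theorem~\ref{index}:} Let $\varphi$ be a closed compactly supported current of type $(p,q)$ for $I$. It is $\bar\partial$-closed, and so is its conjugate. Let $\gamma$ be a smooth form in its compactly supported class. Then $\gamma$ and $\varphi$ have the same inner product with every $L^2$ harmonic form. Hence $\gamma^H$ has type $(p,q)$, and by Theorem~\ref{bundles}(c) it vanishes unless $p=q=n$. In that case the same reasoning applied to $\omega_I\wedge\varphi$ gives $\omega_I\wedge\gamma^H=(\omega_I\wedge\gamma)^H=0$, so $*\gamma^H=(-1)^n\gamma^H$. These conclusions are linear and do not involve $I$, so they hold on all of $\A^k$, and we finish with (\ref{projection}) and (\ref{sign}). A compact complex Lagrangian $X$ has normal bundle $T^*X$, so its self-intersection number is $(-1)^n\chi(X)$. \hfill$\square$

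\paragraph{\bf Remarks} 1. Theorem~\ref{main} covers every complete, non-compact, simply connected hyperk\"ahler $8$-manifold except the products with a K3 factor. In every dimension $4n\geq8$, Theorem~\ref{bundles} shows that a manifold with no compact factor has no $L^2$ harmonic forms of degree at most $3$, since $m\geq1$. By part (a) of that theorem, the conclusion of Theorem~\ref{main} needs no assumption on factors if $\nu(M)>4n-4$. This last bound is sharp, as the product of a K3 surface with $n-1$ Eguchi--Hanson spaces shows.

2. Let $X$ be a compact simply connected complex manifold with $\chi(X)<0$, such as a smooth cubic or quintic threefold. Then the complex manifold $T^*X$ carries no complete hyperk\"ahler metric. Indeed, the image of $H^*_{cpt}(T^*X)$ in $H^*(T^*X)$ is one dimensional, so by the K\"unneth formula there could be no compact factor, and the zero section would contradict Theorem~\ref{index}. By contrast, when $X$ is K\"ahler, Feix \cite{feix} and Kaledin \cite{kaledin} construct circle-invariant hyperk\"ahler metrics near the zero section. The completeness of those metrics is studied in \cite{feix,abasheva}; here no symmetry is assumed.

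3. The proof of Theorem~\ref{main} uses the volume only to know that $m\geq n-1$. Under Hitchin's hypothesis $m=n$, and it is even enough that $\omega_I=d\beta$ outside a compact set, with $\beta$ of linear growth. To see this, note that by (\ref{closed}) the $2$-form $\psi=\langle(1-e)I\,\cdot\,,\cdot\,\rangle$ is coclosed. Then (\ref{complement}) gives
$$\frac12\tr(1-e)=\int u_t\langle\omega_I,\psi\rangle\leq\Big(\int u_t|\beta|^2\Big)^{1/2}\Fi_{1-e}(t)^{1/2}+o(1)\longrightarrow0.$$
We leave open whether $m=n$ whenever $M$ has no compact factor. A positive answer would remove the condition on $\nu$ from Theorem~\ref{main} in all dimensions.

\end{document}
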